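\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bott}{\operatorname{bot}}
\renewcommand{\algorithmicrequire}{\textbf{Input:}}
\renewcommand{\algorithmicensure}{\textbf{Output:}}

\title{Directed All-Pairs Shortest Paths in $o(mn)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that all distances in a directed graph with $n$ nodes, $m$ arcs, and nonnegative integer costs can be computed in $o(mn)$ time whenever $m/n\to\infty$. This improves on the $O(mn)$ bound of Orlin and V\'egh at every density where the size of the output permits an improvement. The algorithm is randomized, is correct with high probability, and takes expected time $O(mn(\log\log d)^4/\log d)$, where $d=m/n$. For real costs that are only added and compared, the same bound holds with $d=m/(n\log n)$. On graphs with $n^{1+\varepsilon}$ arcs, both bounds are within a factor $O((\log\log n)^4)$ of the word-parallel bound $O(mn/\log n)$ for mere reachability. The main idea is to test an arc against $\Theta(\log d)$ sources at once, by a short conversation between its endpoints in which all replies have been computed in advance.
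\end{abstract}

\section{Introduction}

The \emph{all-pairs shortest paths (APSP)} problem asks for the distance between every ordered pair of nodes of a directed graph $G=(N,A,c)$ with $n$ nodes, $m\ge n$ arcs, and nonnegative arc costs. On sparse graphs the benchmark is $mn$, the time needed to inspect every arc once for every source.

Dijkstra's algorithm \cite{Dijkstra} with Fibonacci heaps \cite{FT} solves APSP in time $O(mn+n^2\log n)$. A long line of work has removed the second term. It was lowered to $n^2\log\log n$ by Hagerup \cite{Hagerup} and Thorup \cite{Thorup04} for integer costs, and by Pettie \cite{Pettie} for real costs. Orlin and V\'egh \cite{OV} reached $O(mn)$ for integer costs. They showed that once the costs are approximately balanced, Thorup's linear time algorithm for undirected graphs \cite{Thorup99} carries over to directed graphs. Very recently, $O(mn)$ was also reached for real costs \cite{KK,PRR}. No algorithm that only compares lengths of paths can do better \cite{KKP}.

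\medskip

In this paper we reduce the first term. For integer costs in the word RAM model, we solve APSP in expected time
\begin{equation}\label{eq:main}
O\left(mn\,\frac{(\log\log d)^4}{\log d}\right),
\end{equation}
where $d=\max\{4,m/n\}$. This is $o(mn)$ however slowly $m/n$ tends to infinity. The range cannot be extended, since for $m=O(n)$ the output consists of $\Omega(mn)$ numbers.

For real costs in the comparison-addition model and $m\ge n\log n$, we obtain \eqref{eq:main} with $d=\max\{4,m/(n\log n)\}$. Hence, for every fixed $\varepsilon>0$ and $m\ge n^{1+\varepsilon}$, real-weighted APSP takes time $O(mn(\log\log n)^4/\log n)$. For comparison, when $\varepsilon$ is small and words have $\Theta(\log n)$ bits, the best bound we know for the transitive closure is $O(mn/\log n)$. A second implementation saves a factor $(\log n)^{1/4-o(1)}$ already for $m\ge n\log^{3/2}n$. Theorem~\ref{thm:main} gives the formal statements.

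We are not aware of an earlier $o(mn)$ bound for weighted graphs at any density $m\le n^{3/2}$, even for polynomially bounded integer costs. Unlike the $O(mn)$ algorithm of \cite{OV}, our algorithms are randomized. They may return a wrong answer, with probability at most $n^{-\gamma}$ for any prescribed constant $\gamma$.

\medskip

To explain the method, suppose that $K$ sources each have a tentative label at every node. We would like to know whether an arc $(u,v)$ improves the label of $v$ for \emph{any} of them. After a sampling step, the answer is negative for most arcs, and the task is to confirm this in much less than $K$ time.

Write $x_p(u)$ and $y_p(v)$ for the labels of source $p$ at the two ends of the arc. It suffices to test the source that minimizes $x_p(u)-y_p(v)$. We find it by a knockout tournament among the sources. As in Fredman's work \cite{Fredman}, a match between $p$ and $q$ can be rewritten as
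\begin{equation}\label{eq:fredman}
x_p(u)-y_p(v)\le x_q(u)-y_q(v)
\quad\Longleftrightarrow\quad
x_p(u)-x_q(u)\le y_p(v)-y_q(v)\, .
\end{equation}
The second inequality compares a number known to $u$ with a number known to $v$. Using fingerprints, the two endpoints can make such a comparison by exchanging few bits, so the messages of many matches fit into one word.

Assembling that word would normally cost one operation per match. However, the state of the whole tournament is only $O(K)$ bits long. Every node can therefore compute its message for every possible state in advance, and use this table for all its arcs. For $K=\Theta(\log d)$ the tables are cheap, and each arc is processed in time $O(\log^2K)$.

The factor saved in this way is less than $\log n$, so we cannot afford the usual logarithmic cost of high probability guarantees. This matters in two places. First, short fingerprints collide on a noticeable fraction of the arcs. We catch the collisions with a long checksum that covers many matches at once. Second, the standard reductions from APSP to rounds of arc relaxations use random nodes that hit \emph{all} long shortest paths. We only hit most of them, and repair the remaining labels by a label setting algorithm that skips the nodes whose labels were already correct. For the sparsest graphs, the repair relies on the algorithm of Orlin and V\'egh.

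\subsection{Related work}

\subsubsection{APSP below the $mn$ bound}
On dense graphs, the bound $O(n^3)$ was first improved by Fredman \cite{Fredman}. Chan \cite{Chan10} saved nearly two logarithmic factors, and Williams \cite{Williams} saved a factor $2^{\Omega(\sqrt{\log n})}$. Alman and Vassilevska Williams \cite{AVW} recently gave a truly subcubic algorithm, and the exponent has since been lowered, to about $2.993$ for real costs in \cite{EZ}. These bounds are below $mn$ only when $m$ is close to $n^2$.

For sparse graphs, Chan \cite{Chan12} obtained $o(mn)$ bounds in the \emph{unweighted undirected} case, reaching $O(mn/\log n)$ for $m>n\log^2 n$; see also Blelloch, Vassilevska, and Williams \cite{BVW}. There, nearby sources have almost equal distances to every node, so many distances can be packed into a word. This is no longer true in the presence of arbitrary costs or of directions.

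\subsubsection{Origins of the techniques}
Our algorithm combines several known ideas. Identity \eqref{eq:fredman} underlies many algorithms for dense graphs. There it is usually applied to two intermediate nodes, and the work is shared among their many common neighbours. In a sparse graph two nodes may have at most one common neighbour. We apply the identity to two sources instead.

Comparing numbers by a binary search over hashed prefixes is a standard protocol in communication complexity, see Nisan \cite{Nisan}. Testing many equalities cheaply and then verifying them together is due to Feder, Kushilevitz, Naor, and Nisan \cite{FKNN}. Packed fingerprints are used in signature sort \cite{AHNR} and in algorithms for 3SUM \cite{BDP}. Our sampling of arcs is a simple case of Clarkson's method \cite{Clarkson}.

Random hitting sets for long paths were used by Ullman and Yannakakis \cite{UY}, and nested sequences of them by Zwick \cite{Zwick}. Processing such a sequence from the smallest set to the largest appears in the work of Bernstein and Nanongkai \cite{BN} and of Karczmarz and Sankowski \cite{KS}. Our reduction follows this pattern, with shorter searches and an added repair step.

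\subsection{Overview}
Section~\ref{sec:prelim} fixes the notation and the two models of computation. Section~\ref{sec:relax} shows how to relax all arcs for $K$ sources in time polylogarithmic in $K$ per arc. Section~\ref{sec:apsp} builds the APSP algorithm from this subroutine. Section~\ref{sec:conclusions} lists open questions.

\section{Notation and preliminaries}\label{sec:prelim}
Logarithms have base 2, and $\oplus$ denotes bitwise exclusive or. We write $\dist(s,v)$ for the distance from $s$ to $v$, and $\deg(v)$ for the number of arcs leaving $v$. The graph is simple and $m\ge n\ge4$.

We make two normalizations. Integer costs are made positive by replacing $c(e)$ with $nc(e)+1$; the old distances are recovered by dividing by $n$ and rounding down. Next, we make $G$ strongly connected by adding the missing arcs of a Hamiltonian cycle, each with a cost exceeding the total cost of the original arcs. This at most doubles $m$, and unreachable pairs can be recognized by their large distance. Let $U$ be the total cost of the resulting graph. All distances are at most $U$.

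The \emph{relaxation} of a vector $x\in\R^N$ is the vector $x\otimes c$ given by
\[
(x\otimes c)(v):=\min\{x(u)+c(u,v):\,(u,v)\in A\}\, .
\]
A \emph{Bellman--Ford step} replaces $x$ by the coordinatewise minimum of $x$ and $x\otimes c$. It preserves the property $x\ge\dist(s,\cdot)$.

\subsection{Computational models}\label{sec:models}

\paragraph{The word RAM model}
Words have $w\ge\log n$ bits, and each cost is an integer that fits into a word. Arithmetic (including multiplication and division), comparisons, shifts, bitwise operations, and drawing a random word take constant time. The same then holds for integers of $O(w)$ bits, which we also call words.

\paragraph{The comparison-addition model}
Costs are real numbers, and the only operations on reals are additions and comparisons. Differences are compared by moving terms to the other side. All other work is done on a word RAM with $w=\Theta(\log n)$, as in \cite{Chan10}, and is included in the running time.

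\medskip

To treat both models together, we set
\[
\sigma:=\begin{cases}1&\text{in the word RAM model,}\\ \log n&\text{in the comparison-addition model.}\end{cases}
\]

\subsection{Two operations on words}
A random function $h$ into the $\ell$-bit integers is \emph{pairwise independent} if $h(z)$ and $h(z')$ are independent and uniform whenever $z\ne z'$.

\begin{lemma}[Dietzfelbinger \cite{Dietzfelbinger}]\label{lem:hash}
Let $\alpha,\alpha'$ be independent uniform $(r+\ell)$-bit integers. Then $h(z)=\lfloor((\alpha z+\alpha')\bmod 2^{r+\ell})/2^r\rfloor$ is a pairwise independent function from $r$-bit to $\ell$-bit integers.
\end{lemma}

For $r,\ell=O(w)$, such a function can be drawn and evaluated in constant time. The next lemma is a standard use of word parallelism.

\begin{lemma}\label{lem:fields}
Let $k$ be a power of two, let $\ell$ be even, and let $F=\ell+1$ satisfy $kF=O(w)$. Let $X=\sum_{i<k}X_i2^{iF}$ and $Y=\sum_{i<k}Y_i2^{iF}$, where the \emph{fields} $X_i,Y_i$ are $\ell$-bit integers. In constant time, we can compute the $k$-bit integer whose bit number $iF\bmod k$ indicates whether $X_i\le Y_i$.
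\end{lemma}
\begin{proof}
The constants $H=\sum_{i<k}2^{iF+\ell}$ and $M=\sum_{j<F}2^{jk}$ are geometric sums and can be obtained by division. Compute $Y+H-X$, keep only the bits of $H$, and shift right by $\ell$. The result is $Z=\sum_{i<k}Z_i2^{iF}$, where $Z_i\in\{0,1\}$ indicates $X_i\le Y_i$.

Since $F$ is odd, the numbers $iF\bmod k$ for $i<k$ are distinct. Thus the exponents $iF+jk$ in the product $ZM$ are distinct, and there are no carries. For every $i$, exactly one of these exponents lies in $[(F-1)k,Fk)$, namely the one with $j=F-1-\lfloor iF/k\rfloor$. We return these $k$ bits of $ZM$.
\end{proof}

Two applications of the lemma also tell us which fields of $X$ and $Y$ are equal.

\section{Relaxing the arcs for many sources at once}\label{sec:relax}
Computing $K$ relaxations directly takes $\Theta(mK)$ time. In this section we prove the following bounds.

\begin{theorem}\label{thm:relax}
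Let $\gamma>0$ be a constant, and let $K$ be a power of two with $2\le K\le\log n$. Suppose we are given vectors $x_1,\ldots,x_K\in[0,U]^N$, which are integral in the word RAM model. Then $x_1\otimes c,\ldots,x_K\otimes c$ can be computed, with error probability at most $n^{-\gamma}$, in expected time
\begin{enumerate}[(a)]
\item\label{relax:a} $O(m\log^2K+\sigma n\,2^{O(K)})$, in either model;
\item\label{relax:b} $O((m+nK^3)\log^3K+nK^2\log n)$, in the comparison-addition model, provided that $K\le\delta\log^{1/4}n$ for a suitable absolute constant $\delta>0$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:sample} reduces the problem to selecting one index for every arc. Section~\ref{sec:tournament} describes the tournament that makes this selection, and proves its correctness. Sections~\ref{sec:tables} and~\ref{sec:lowdeg} give the two implementations.

\subsection{Selecting one source per arc}\label{sec:sample}
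The subroutine \textsc{Tournament} receives vectors $x_1,\ldots,x_K$ and $y_1,\ldots,y_K$ in $[0,2U]^N$. It returns a \emph{winner} $p(e)\in\{1,\ldots,K\}$ for every arc $e$, and it \emph{marks} some arcs as unreliable. We prove the next lemma in Section~\ref{sec:tournament}.

\begin{lemma}\label{lem:tournament}
For every input of \textsc{Tournament}, the following hold.
\begin{enumerate}[(i)]
\item\label{t:mark} Each arc is marked with probability at most $1/K$.
\item\label{t:correct} With probability at least $1-n^{-\gamma}$, the winner of every unmarked arc $(u,v)$ minimizes $x_p(u)-y_p(v)$ over all $p$.
\end{enumerate}
\end{lemma}

Algorithm~\ref{alg:relax} first relaxes a random sample of the arcs, which gives upper bounds $y_p\ge x_p\otimes c$. Call an arc $(u,v)$ \emph{improving} if $x_p(u)+c(u,v)<y_p(v)$ for some $p$. The tournament serves to recognize the improving arcs.

\begin{algorithm}[htb]
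\caption{\textsc{Relax-All}}\label{alg:relax}
\begin{algorithmic}[1]
\Require Vectors $x_1,\ldots,x_K\in[0,U]^N$.
\Ensure The vectors $z_p=x_p\otimes c$, with high probability.
\State put every arc into $R$ independently with probability $1/K$ ;
\State for every node, add one fixed entering arc to $R$ ;
\For{all $p$ and all $v\in N$}
 \State $y_p(v)\gets\min\{x_p(u)+c(u,v):(u,v)\in R\}$ ; $z_p(v)\gets y_p(v)$ ;\label{l:sample}
\EndFor
\State call \textsc{Tournament} on the vectors $x_p$ and $y_p$ ;
\For{$e=(u,v)\in A$}
 \If{$e$ is marked or $x_{p(e)}(u)+c(e)<y_{p(e)}(v)$}\label{l:test}
  \State $z_p(v)\gets\min\{z_p(v),x_p(u)+c(e)\}$ for all $p$ ;\label{l:brute}
 \EndIf
\EndFor
\State \Return $z_1,\ldots,z_K$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:relax}
Algorithm~\ref{alg:relax} is correct with probability at least $1-n^{-\gamma}$. Apart from the call to \textsc{Tournament}, it takes expected time $O(m+nK^3)$.
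\end{lemma}
\begin{proof}
Assume the event in Lemma~\ref{lem:tournament}\eqref{t:correct}. Then every improving arc passes the test in line~\ref{l:test}, and is relaxed for all $p$. No other arc gives a value below $y_p(v)$. Hence $z_p=x_p\otimes c$.

The expected size of $R$ is at most $m/K+n$, so line~\ref{l:sample} takes expected time $O(m+nK)$ in total. Fix $p$ and $v$, and order the arcs entering $v$ by $x_p(u)+c(u,v)$, breaking ties in a fixed way. The $j$-th arc can have a value below $y_p(v)$ only if none of the first $j$ arcs is in $R$. The expected number of such arcs is thus at most $\sum_{j\ge1}(1-1/K)^j<K$.

Consequently, the expected number of improving arcs is at most $nK^2$. By Lemma~\ref{lem:tournament}\eqref{t:mark}, the expected number of marked arcs is at most $m/K$. Only these two kinds of arcs reach line~\ref{l:brute}, where each costs $O(K)$.
\end{proof}

\subsection{The tournament}\label{sec:tournament}
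We refer to the indices $1,\ldots,K$ as \emph{players}. Each arc runs its own tournament.

\paragraph{Keys}
For every pair of players $p<q$, we give each node $v$ a \emph{tail key} $a_{pq}(v)$ and a \emph{head key} $b_{pq}(v)$. The keys are nonnegative integers of $r=O(w)$ bits such that, for all nodes $u$ and $v$,
\begin{equation}\label{eq:keys}
a_{pq}(u)\le b_{pq}(v)\quad\Longleftrightarrow\quad x_p(u)-y_p(v)\le x_q(u)-y_q(v)\, .
\end{equation}
In the word RAM model we take $a_{pq}(v)=x_p(v)-x_q(v)+2U$ and $b_{pq}(v)=y_p(v)-y_q(v)+2U$. In the comparison-addition model we sort the $2n$ differences $x_p(v)-x_q(v)$ and $y_p(v)-y_q(v)$ together, and use their ranks, giving equal ranks to equal numbers. In both cases \eqref{eq:keys} follows from \eqref{eq:fredman}. Computing all keys takes time $O(\sigma nK^2)$.

Let $k$ be the largest power of two with $k\le K/\log K$. Let $\ell$ be the smallest even integer with $\ell\ge\max\{r/k,\,3\log K\}$. Since $k\log K\le K\le w$, we have $k(\ell+1)=O(w)$.

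We view a key $a$ as a sequence of $k$ \emph{digits} $a[0],\ldots,a[k-1]$ of $\ell$ bits each, starting with the most significant one. For $0\le j<k$, let $a|_j$ be the integer formed by the first $j$ digits, with $a|_0=0$. For two keys $a$ and $b$, let $j^*(a,b)$ be the largest $j<k$ with $a|_j=b|_j$. Then
\begin{equation}\label{eq:digit}
a\le b\quad\Longleftrightarrow\quad a[j^*]\le b[j^*]\, ,\qquad\text{where }j^*=j^*(a,b)\, .
\end{equation}

\paragraph{Matches and heats}
Fix a complete binary tree whose leaves are the players. Each inner vertex is a \emph{match} between the winners of its two subtrees. We divide the matches of each height into \emph{heats} of at most $k$ matches, using as few heats as possible, and play the heats in order of height. There are at most $K/k+\log K\le3\log K$ heats. The matches of a heat receive distinct \emph{slots} in $\{0,\ldots,k-1\}$. Two players can meet in only one match, so a pair $p<q$ determines its slot.

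Using Lemma~\ref{lem:hash}, we independently draw the following functions, which are shared by all arcs:
\begin{itemize}
\item a \emph{fingerprint} function $h$ with $\ell$-bit values;
\item for every slot $i$, a \emph{checksum} function $g_i$ with $\Gamma$-bit values, where $\Gamma=\lceil(\gamma+2)\log n\rceil$.
\end{itemize}
Algorithm~\ref{alg:heat} shows how an arc plays a heat. It looks for $j^*$ in every match by binary search, checks all the results together, and then applies \eqref{eq:digit}. An arc goes on playing even after it has been marked. The last remaining player is $p(e)$.

\begin{algorithm}[htb]
\caption{\textsc{Play-Heat}}\label{alg:heat}
\begin{algorithmic}[1]
\Require An arc $e=(u,v)$, and the players $p_i<q_i$ who meet in each slot $i$ of the heat.
\State $a_i\gets a_{p_iq_i}(u)$ ; $b_i\gets b_{p_iq_i}(v)$ ; $j_i\gets0$, for every slot $i$ ;
\For{$\tau=k/2,k/4,\ldots,1$}\Comment{search rounds}
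 \For{every slot $i$}
  \If{$h(a_i|_{j_i+\tau})=h(b_i|_{j_i+\tau})$} $j_i\gets j_i+\tau$ ;\EndIf
 \EndFor
\EndFor
\If{$\bigoplus_i g_i(a_i|_{j_i})\ne\bigoplus_i g_i(b_i|_{j_i})$} mark $e$ ;\Comment{check round}\EndIf
\For{every slot $i$}\Comment{decision round}
 \State eliminate $q_i$ if $a_i[j_i]\le b_i[j_i]$, and eliminate $p_i$ otherwise.
\EndFor
\end{algorithmic}
\end{algorithm}

The search can err in one direction only, which is why a single equality certifies its result.

\begin{lemma}\label{lem:onesided}
After the search rounds, $j_i\ge j^*(a_i,b_i)$ for every slot $i$. Hence, if $a_i|_{j_i}=b_i|_{j_i}$, then $j_i=j^*(a_i,b_i)$.
\end{lemma}
\begin{proof}
We claim that $j^*<j_i+2\tau$ before the round with step $\tau$, and that $j^*<j_i+\tau$ after it. The first inequality holds at the start, since $j^*<k$. If the fingerprints agree, then $j_i$ grows by $\tau$, and the second inequality follows from the first. If they differ, then the prefixes of length $j_i+\tau$ differ, and again $j^*<j_i+\tau$. For $\tau=1$ we obtain $j^*\le j_i$. The last statement follows from $j_i<k$ and the maximality of $j^*$.
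\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tournament}]
\eqref{t:mark} Fix an arc. Consider the \emph{exact run} of its tournament, in which the search rounds compare the prefixes themselves. This run does not depend on the random functions, and it compares at most $(K-1)\log k\le K^2$ pairs of prefixes. The probability that $h$ agrees on some unequal pair among them is at most $K^22^{-\ell}\le1/K$.

If this does not happen, the actual run coincides with the exact run. Every search then ends with $a_i|_{j_i}=b_i|_{j_i}$, so all checksums agree and the arc is not marked.

\eqref{t:correct} Fix $h$. This determines all counters and winners, since the functions $g_i$ only affect the marks. Consider an arc $(u,v)$. Suppose first that all its searches end with $a_i|_{j_i}=b_i|_{j_i}$. By Lemma~\ref{lem:onesided}, \eqref{eq:digit}, and \eqref{eq:keys}, each match is won by a player whose value $x_p(u)-y_p(v)$ is at most that of the opponent. The overall winner is therefore a minimizer.

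Otherwise, fix a heat and a slot $i$ with $a_i|_{j_i}\ne b_i|_{j_i}$. The value $g_i(a_i|_{j_i})\oplus g_i(b_i|_{j_i})$ is uniform, and it is independent of the terms from the other slots. Hence the two checksums of this heat agree with probability $2^{-\Gamma}$. Summing over the arcs, the probability that some unmarked arc has a wrong winner is at most $m2^{-\Gamma}\le n^{-\gamma}$.
\end{proof}

\subsection{Computing the messages in advance}\label{sec:tables}
A tournament consists of $O(\log K)$ heats of $\log k+2$ rounds each, so it has $O(\log^2K)$ rounds. We now show how an arc can play a round in constant time.

\paragraph{States}
The \emph{state} of an arc consists of the number of the current round, the set of players not yet eliminated, and the counters $j_i$. The set takes $K$ bits, and the counters take $k\log k\le K$ bits. Thus a state is a string of at most $\beta K$ bits, for an absolute constant $\beta$. The state determines the players $p_i,q_i$ in every slot. The mark of the arc is stored separately.

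\paragraph{Messages}
In each round, the tail of the arc contributes one word, called its \emph{message}:
\begin{itemize}
\item in a search round, the word with $h(a_i|_{j_i+\tau})$ in field $i$;
\item in a check round, the word $\bigoplus_ig_i(a_i|_{j_i})$;
\item in a decision round, the word with $a_i[j_i]$ in field $i$.
\end{itemize}
The fields are laid out as in Lemma~\ref{lem:fields}, and unused fields are zero. The message of the head is defined in the same way from the keys $b_i$.

\begin{lemma}\label{lem:round}
After $2^{O(K)}$ preprocessing time, a round of any arc can be carried out in constant time, given the state of the arc and the two messages.
\end{lemma}
\begin{proof}
A check round is a single equality test. In a search or decision round, Lemma~\ref{lem:fields} gives the outcomes of all comparisons as one $k$-bit integer. The next state is a function of the current state and this integer. We tabulate this function, as well as the winner in every final state. The tables have $2^{O(K)}$ entries, each computable in time polynomial in $K$.
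\end{proof}

It remains to produce the messages. For a node $u$, a pair $p<q$ with slot $i$, and $0\le j<k$, define three \emph{base words}:
\[
h(a_{pq}(u)|_j)\text{ placed in field }i,\qquad
g_i(a_{pq}(u)|_j),\qquad
a_{pq}(u)[j]\text{ placed in field }i.
\]
A node has at most $3k\binom K2\le2K^3$ base words as a tail. It has as many as a head, defined from the keys $b_{pq}$. All base words can be computed in time $O(nK^3)$. The definitions give the following property.
\begin{equation}\label{eq:xor}
\parbox{0.85\textwidth}{\emph{The message of a tail or head is the exclusive or of at most $k$ of its base words. The indices of these base words depend only on the state of the arc.}}
\end{equation}
In particular, two arcs that leave the same node and are in the same state receive the same message from it.

\begin{proof}[Proof of Theorem~\ref{thm:relax}\eqref{relax:a}]
For every node and every state, we compute and store the message of the node as a tail and as a head. By \eqref{eq:xor}, this takes time $n2^{O(K)}$. A round of an arc now consists of two table lookups and an application of Lemma~\ref{lem:round}. Including the computation of the keys, \textsc{Tournament} takes time $O(m\log^2K+n2^{O(K)}+\sigma nK^2)$. Lemma~\ref{lem:relax} completes the proof.
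\end{proof}

\subsection{An implementation for small degrees}\label{sec:lowdeg}
If $m/n$ is polylogarithmic, then tables of size $2^{O(K)}$ at the nodes limit $K$ to $O(\log\log n)$. We can afford a larger $K$ by using one table for all nodes, and serving many arcs of a node together. Let $B=2K^3$. We pad the list of base words of every tail and head with zeros to length $B$.

\begin{lemma}\label{lem:block}
Assume $w=\Theta(\log n)$ and $\beta KB\le\frac14\log n$. After $O(n)$ preprocessing time, the messages of one tail or head for any $B$ given states can be computed from its base words in time $O(B\log B)$.
\end{lemma}
\begin{proof}
Since $B\le\frac18\log n$, there is a multiple $W$ of $B$ with $\frac18\log n\le W\le\frac14\log n$. The operation $\oplus$ acts on each bit separately. We may therefore cut the base words into $O(1)$ pieces and assume that they have $W$ bits.

Write the base words as the rows of a $B\times B$ array whose cells have $W/B$ bits. We transpose this array in the usual way. For each $\tau=B/2,\ldots,1$, we exchange the cells $(i,j+\tau)$ and $(i+\tau,j)$ for all $i,j\in\{0,\ldots,B-1\}$ in which the bit of value $\tau$ is zero. With shifts and masks, one pair of rows is handled in constant time. After $O(B\log B)$ steps, every column of the original array is stored in one word.

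By \eqref{eq:xor}, the $j$-th cells of the $B$ messages are a function of the $j$-th column and the $B$ states. This function is the same for all $j$ and all nodes. Its argument has at most $W+\beta KB\le\frac12\log n$ bits, so it can be tabulated in time $\sqrt n\log^{O(1)}n=O(n)$. We pack the $B$ states into a word and make one lookup per column. A second transposition gives the messages.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}\eqref{relax:b}]
Let $\delta=(8\beta)^{-1/4}$, so that Lemma~\ref{lem:block} applies. The preprocessing of Lemma~\ref{lem:round} takes time $2^{O(K)}=O(n)$. Divide the arcs leaving each node into blocks of $B$ arcs and at most one smaller block. Do the same for the arcs entering each node. This gives $O(m/B+n)$ blocks.

All arcs play each round at the same time. We compute their messages block by block, and then apply Lemma~\ref{lem:round} to every arc. A round takes time $O((m+nK^3)\log K)$. There are $O(\log^2K)$ rounds, and the keys take time $O(nK^2\log n)$. The bound now follows from Lemma~\ref{lem:relax}.
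\end{proof}

\section{The all-pairs algorithm}\label{sec:apsp}
We now prove the main result. Recall that $\sigma=1$ in the word RAM model and $\sigma=\log n$ in the comparison-addition model.

\begin{theorem}\label{thm:main}
Let $\gamma>0$ be a constant. All distances in a directed graph with $n$ nodes, $m$ arcs, and nonnegative costs can be computed, with error probability at most $n^{-\gamma}$, within the following expected times.
\begin{enumerate}[(a)]
\item\label{main:a} In either model, if $m\ge\sigma n$ and $d=\max\{4,m/(\sigma n)\}$, in time $O\left(mn(\log\log d)^4/\log d\right)$.
\item\label{main:b} In the comparison-addition model, if $m\ge n\log^{3/2}n$, in time $O\bigl(mn(\log\log n)^5/\log^{1/4}n\bigr)$.
\end{enumerate}
\end{theorem}

\subsection{Description of the algorithm}
Let $L=\log K$. We draw sets of \emph{hubs} $N=H_0\supseteq H_1\supseteq\dots\supseteq H_L$, keeping each node of $H_i$ in $H_{i+1}$ independently with probability $1/2$. For $i=L,L-1,\ldots,0$, we compute the distances from and to all nodes of $H_i$.

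At level $i<L$, a source already knows its distances to the nodes of $H_{i+1}$. A typical shortest path contains such a node about $2^{i+1}$ arcs before its end. Thus, slightly more than $2^{i+1}$ Bellman--Ford steps make most labels correct. The number of steps doubles from one level to the one above, while the expected number of sources halves.

The remaining labels are corrected by the subroutine \textsc{Repair}. It does not need to be told which labels are wrong. The following lemma is proved in Section~\ref{sec:repair}.

\begin{lemma}\label{lem:repair}
After $O(m\sqrt n\log n)$ preprocessing time, the following query \textsc{Repair}$(s,x,x')$ can be answered. The input is a node $s$, a vector $x$ with $\dist(s,\cdot)\le x\le U$ (integral in the word RAM model), and the vector $x'=\min\{x,x\otimes c\}$. The output is $\dist(s,\cdot)$, and the time is
\[
O\Bigl(\sigma n+\sum_{v:\,x(v)>\dist(s,v)}\deg(v)\Bigr)\, .
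\]
\end{lemma}

In particular, the distances from a single source can be found in time $O(m+\sigma n)$. We carry out the preprocessing both for $G$ and for its reverse.

\begin{algorithm}[htb]
\caption{\textsc{All-Pairs}}\label{alg:apsp}
\begin{algorithmic}[1]
\Require A strongly connected graph $G=(N,A,c)$, and $K=2^L$ with $2\le K\le\log n$.
\Ensure All distances in $G$, with high probability.
\State draw the sets $H_0\supseteq H_1\supseteq\dots\supseteq H_L$ ;
\State compute the distances from and to every node of $H_L$, one node at a time ;\label{l:top}
\For{$i=L-1,\ldots,0$}
 \State $t_i\gets2^{i+1}L$ ;
 \For{$s\in H_i$}\label{l:first}
  \State $x_s(v)\gets\dist(s,v)$ for $v\in H_{i+1}\cup\{s\}$, and $x_s(v)\gets U$ for all other $v$ ;\label{l:init}
 \EndFor
 \State divide $H_i$ into $\lceil|H_i|/K\rceil$ batches of at most $K$ sources ;
 \For{every batch}
  \State apply $t_i$ Bellman--Ford steps to its vectors $x_s$, using \textsc{Relax-All} ;\label{l:bf}
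  \State $x'_s\gets\min\{x_s,x_s\otimes c\}$ for its sources $s$, using \textsc{Relax-All} ;
  \State $\dist(s,\cdot)\gets\textsc{Repair}(s,x_s,x'_s)$ for its sources $s$ ;\label{l:last}
 \EndFor
 \State repeat lines \ref{l:first}--\ref{l:last} in the reverse graph.
\EndFor
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:apsp} gives the details. A batch with fewer than $K$ sources is padded with copies of one of them. The distances needed in line~\ref{l:init} were found at level $i+1$, by the computation in the opposite direction.

\subsection{Analysis}
We first analyze the \emph{ideal run}, in which any wrong output of \textsc{Relax-All} is replaced by the correct one at no cost. By downward induction on $i$, every call to \textsc{Repair} in this run has a valid input. Since $H_0=N$, the ideal run finds all distances.

\begin{lemma}\label{lem:wrong}
Fix $i<L$ and nodes $s,v$. In the ideal run, the probability that $s\in H_i$ and $x_s(v)>\dist(s,v)$ after line~\ref{l:bf} of level $i$ is at most $1/(2^iK)$.
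\end{lemma}
\begin{proof}
Fix a simple shortest $s$--$v$ path. Suppose that it contains a node of $H_{i+1}\cup\{s\}$ at most $t_i$ arcs before $v$. The initial label of that node is correct, and hence so is the label of $v$ after $t_i$ Bellman--Ford steps.

Thus, $x_s(v)$ can be wrong only if the path has more than $t_i$ arcs and none of its last $t_i$ nodes lies in $H_{i+1}$. These nodes are different from $s$, so their membership is independent of the event $s\in H_i$. The probability is therefore at most
\[
2^{-i}\left(1-2^{-i-1}\right)^{t_i}\le2^{-i}e^{-L}\le\frac1{2^iK}\, .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:time}
Suppose that \textsc{Relax-All} takes expected time at most $P$ on every input, where $P\ge nK$. Then the ideal run takes expected time
\[
O\left(\frac{n\log^2K}{K}\,P+\frac{mn}{K}+\sigma n^2\right).
\]
\end{lemma}
\begin{proof}
Since $K\le\log n$, the preprocessing of Lemma~\ref{lem:repair} takes time $O(mn/K)$. The expected size of $H_i$ is $n/2^i$. Hence line~\ref{l:top} takes expected time $O((m+\sigma n)n/K)$, and all initializations take expected time $O(n^2)$.

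The expected number of calls to \textsc{Relax-All} is at most
\[
2\sum_{i<L}\left(\frac n{2^iK}+1\right)(t_i+1)=O\left(\frac{nL^2}K+KL\right)=O\left(\frac{n\log^2K}K\right).
\]
Each call uses fresh random bits, so its expected time, given the past, is at most $P$. Taking the minima after a call costs $O(nK)=O(P)$.

By Lemmas~\ref{lem:repair} and~\ref{lem:wrong}, applied to $G$ and to its reverse, the repairs of level $i$ take expected time
\[
O\left(\frac n{2^i}\,\sigma n+\frac{nm}{2^iK}\right).
\]
The sum of these terms over all levels is $O(\sigma n^2+mn/K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part \eqref{main:a}.} By Theorem~\ref{thm:relax}\eqref{relax:a}, we may take $P=O(m\log^2K+\sigma n2^{\kappa K})$ for a constant $\kappa\ge1$. Let $K$ be the largest power of two with $K\le\max\{2,(\log d)/(2\kappa)\}$. Then $K=\Theta(\log d)$ and $2^{\kappa K}=O(\sqrt d)$. Also $K\le\log n$, because $d\le n$. Lemma~\ref{lem:time} gives the bound
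\[
O\left(\frac{mn\log^4K}K+\sigma n^2\sqrt d\right).
\]
Since $\sigma nd\le4m$, the second term is $O(mn/\sqrt d)$, and the claimed bound follows.

\emph{Part \eqref{main:b}.} We may assume that $n$ is large. Let $K$ be the largest power of two with $K\le\delta\log^{1/4}n$. Since $m\ge n\log^{3/2}n$, both $nK^3$ and $nK^2\log n$ are $O(m)$. Theorem~\ref{thm:relax}\eqref{relax:b} thus gives $P=O(m\log^3K)$. As $\sigma n^2=O(mn/K)$, Lemma~\ref{lem:time} gives the bound $O(mn\log^5K/K)$.

\emph{From the ideal run to the actual run.} For both choices of $K$, and for all outcomes of the random choices, the ideal run makes $O(n\log K)$ calls to \textsc{Relax-All} and takes $O(n^4)$ steps. We stop the actual run if it exceeds this number of steps. Choose the constant in Theorem~\ref{thm:relax} so large that, with probability at least $1-n^{-\gamma-4}$, no call errs. In that event the two runs coincide. The opposite event adds $O(1)$ to the expected time.
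\end{proof}

\subsection{The repair step}\label{sec:repair}
A \emph{label setting} algorithm starts with the label $0$ at the source $s$ and the label $\infty$ elsewhere. It makes the nodes permanent one at a time, beginning with $s$, and the label of a node equals its distance when this happens. It then \emph{scans} the node, that is, it relaxes the arcs leaving it. We will leave out scans that are known to change no label. This does not alter the rest of the run.

If the remaining scans involve $m'$ arcs, then Dijkstra's algorithm with Fibonacci heaps takes time $O(n\log n+m')$ \cite{FT}. For integer costs we need $O(n+m')$, and we obtain it from the work of Orlin and V\'egh.

Let $\bott(u,v)$ be the smallest possible value of the largest arc cost on a $u$--$v$ path. A \emph{component hierarchy} is a rooted tree with leaf set $N$ in which every inner vertex $z$ carries a positive integer $\lambda(z)$. These numbers are powers of two, and they at least double from child to parent. Further, if $z$ is the least common ancestor of two distinct nodes $u$ and $v$, then
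\begin{itemize}
\item $\bott(u,v)\ge\lambda(z)$, and
\item some $u$--$v$ path uses only nodes below $z$ and arcs of cost at most $3\lambda(z)$.
\end{itemize}
A graph with such a hierarchy satisfies $\bott(v,u)\le3\bott(u,v)$, so it is 3-min-balanced in the terminology of \cite{OV}.

\begin{theorem}[Orlin and V\'egh \cite{OV}]\label{thm:ov}
In the word RAM model, the following hold for strongly connected graphs with positive integer costs.
\begin{enumerate}[(i)]
\item\label{ov:pre} In time $O(m\sqrt n\log n)$, one can find a positive integer $\mu=O(n^3)$ and an integer vector $\pi$ such that the costs $\hat c(u,v)=\mu c(u,v)+\pi(u)-\pi(v)$ are positive, together with a component hierarchy for $\hat c$.
\item\label{ov:query} Given a component hierarchy, there is a label setting algorithm that takes time $O(n)$, plus amortized constant time for every arc that it scans.
\end{enumerate}
\end{theorem}

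Part~\eqref{ov:pre} is Theorem 3.1(b) of \cite{OV}, with the scaling described at the start of their Section 4. Part~\eqref{ov:query} is their Theorem 4.4, with the time itemized as in the proof of their Lemma 4.5.

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Let $G_s$ be obtained from $G$ by adding an arc $(s,v)$ of cost $x'(v)$ for every $v\ne s$. Of two parallel arcs we keep the cheaper one. Only the list of arcs leaving $s$ changes, so this takes time $O(n)$. Since $x'\ge\dist(s,\cdot)$, the distances from $s$ are the same in $G_s$ and in $G$.

Run a label setting algorithm in $G_s$. After the scan of $s$, every node $v$ has a label at most $x'(v)$. Suppose that a node $u\ne s$ becomes permanent with the label $x(u)$. For every arc $(u,v)$, the label of $v$ is then at most
\[
x'(v)\le x(u)+c(u,v)\, .
\]
Hence the scan of $u$ would change nothing, and we leave it out. Apart from $s$, we only scan the nodes $u$ with $x(u)>\dist(s,u)$. With Dijkstra's algorithm, this proves the lemma in the comparison-addition model.

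In the word RAM model, the preprocessing is Theorem~\ref{thm:ov}\eqref{ov:pre} for $G$. We apply the same transformation of the costs to the new arcs. The length of every $s$--$v$ path is multiplied by $\mu$ and shifted by $\pi(s)-\pi(v)$, so labels can be converted in constant time.

The transformed cost of a new arc $(s,v)$ is at least the transformed length of a shortest $s$--$v$ path in $G$. It is therefore positive, and at least the transformed cost of each arc on that path. Hence the new arcs decrease no value $\bott(\cdot,\cdot)$. The paths required by the hierarchy are still present, so the hierarchy of $G$ is also a hierarchy of $G_s$. Theorem~\ref{thm:ov}\eqref{ov:query} now gives the time bound.
\end{proof}

Theorem~\ref{thm:ov} is needed only for very sparse graphs. With Thorup's priority queue \cite{Thorup04} in its place, the term $\sigma n$ in Lemma~\ref{lem:repair} becomes $n\log\log n$ for integer costs. This is enough for Theorem~\ref{thm:main}\eqref{main:a} whenever $m\ge n(\log\log n)^2$.

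\section{Conclusions}\label{sec:conclusions}
We have shown that $mn$ is not the complexity of directed APSP with integer costs at any superlinear density, once randomization with a small error probability is allowed. The same holds for real costs when $m/(n\log n)\to\infty$.

The bounds of Theorem~\ref{thm:main} carry over to the diameter, the radius, and all eccentricities. They also apply to the length of a shortest directed cycle, which is the minimum of $c(u,v)+\dist(v,u)$ over the arcs. For that problem they improve on the $O(mn)$ bound of Orlin and Sede\~no-Noda \cite{OS}. Negative costs without negative cycles can be removed beforehand by Johnson's reweighting \cite{Johnson}, since the required potential can be computed polynomially faster than $mn$ \cite{Fineman,HLLZ}.

Several questions remain. Our algorithm trusts its checksums, and we do not know an $o(mn)$ algorithm for sparse graphs that is deterministic, or even one that never errs. For real costs, sorting the keys prevents a gain when $m=O(n\log n)$. At polylogarithmic average degree we save a factor $(\log n)^{1/4-o(1)}$, and a factor $(\log n)^{1-o(1)}$ may be possible there too. Finally, all our savings are at most logarithmic. On graphs with $n^{1+\varepsilon}$ arcs for small $\varepsilon$, a larger saving would also improve on the word-parallel bound for the transitive closure.

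\begin{thebibliography}{99}\small

\bibitem{AVW} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem{AHNR} A.~Andersson, T.~Hagerup, S.~Nilsson, and R.~Raman. Sorting in linear time? \emph{J. Comput. Syst. Sci.}, 57(1), 1998.

\bibitem{BDP} I.~Baran, E.~D. Demaine, and M.~P\v{a}tra\c{s}cu. Subquadratic algorithms for 3SUM. \emph{Algorithmica}, 50(4), 2008.

\bibitem{BN} A.~Bernstein and D.~Nanongkai. Distributed exact weighted all-pairs shortest paths in near-linear time. In \emph{STOC}, 2019.

\bibitem{BVW} G.~E. Blelloch, V.~Vassilevska, and R.~Williams. A new combinatorial approach for sparse graph problems. In \emph{ICALP}, 2008.

\bibitem{Chan10} T.~M. Chan. More algorithms for all-pairs shortest paths in weighted graphs. \emph{SIAM J. Comput.}, 39(5), 2010.

\bibitem{Chan12} T.~M. Chan. All-pairs shortest paths for unweighted undirected graphs in $o(mn)$ time. \emph{ACM Trans. Algorithms}, 8(4), 2012.

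\bibitem{Clarkson} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM}, 42(2), 1995.

\bibitem{Dietzfelbinger} M.~Dietzfelbinger. Universal hashing and $k$-wise independent random variables via integer arithmetic without primes. In \emph{STACS}, 1996.

\bibitem{Dijkstra} E.~W. Dijkstra. A note on two problems in connexion with graphs. \emph{Numer. Math.}, 1, 1959.

\bibitem{EZ} I.~B. Essayag and A.~L. Zabokritskiy (Yohananov). Faster deterministic all-pairs shortest paths with real edge weights. arXiv:2611.17215, 2026.

\bibitem{FKNN} T.~Feder, E.~Kushilevitz, M.~Naor, and N.~Nisan. Amortized communication complexity. \emph{SIAM J. Comput.}, 24(4), 1995.

\bibitem{Fineman} J.~T. Fineman. Single-source shortest paths with negative real weights in $\tilde O(mn^{8/9})$ time. In \emph{STOC}, 2024.

\bibitem{Fredman} M.~L. Fredman. New bounds on the complexity of the shortest path problem. \emph{SIAM J. Comput.}, 5(1), 1976.

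\bibitem{FT} M.~L. Fredman and R.~E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. \emph{J. ACM}, 34(3), 1987.

\bibitem{Hagerup} T.~Hagerup. Improved shortest paths on the word RAM. In \emph{ICALP}, 2000.

\bibitem{HLLZ} I.~M. Hair, G.~Z. Li, J.~Li, and J.~Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346, 2026.

\bibitem{Johnson} D.~B. Johnson. Efficient algorithms for shortest paths in sparse networks. \emph{J. ACM}, 24(1), 1977.

\bibitem{KS} A.~Karczmarz and P.~Sankowski. A deterministic parallel APSP algorithm and its applications. In \emph{SODA}, 2021.

\bibitem{KKP} D.~R. Karger, D.~Koller, and S.~J. Phillips. Finding the hidden path: time bounds for all-pairs shortest paths. \emph{SIAM J. Comput.}, 22(6), 1993.

\bibitem{KK} K.~Kawarabayashi and Y.~Kohara. Report-and-Run: a simple optimal algorithm for all-pairs shortest paths in sparse graphs. arXiv:2612.03886, 2026.

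\bibitem{Nisan} N.~Nisan. The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, volume~1, 1993.

\bibitem{OS} J.~B. Orlin and A.~Sede\~no-Noda. An $O(nm)$ time algorithm for finding the min length directed cycle in a graph. In \emph{SODA}, 2017.

\bibitem{OV} J.~B. Orlin and L.~A. V\'egh. Directed shortest paths via approximate cost balancing. \emph{J. ACM}, 70(1). First posted on arXiv in July 2020.

\bibitem{Pettie} S.~Pettie. A new approach to all-pairs shortest paths on real-weighted graphs. \emph{Theoret. Comput. Sci.}, 312(1), 2004.

\bibitem{PRR} Pruned Report-and-Run: an optimal APSP algorithm under the path-comparison model. arXiv:2612.10885, 2026.

\bibitem{Thorup99} M.~Thorup. Undirected single-source shortest paths with positive integer weights in linear time. \emph{J. ACM}, 46(3), 1999.

\bibitem{Thorup04} M.~Thorup. Integer priority queues with decrease key in constant time and the single source shortest paths problem. \emph{J. Comput. Syst. Sci.}, 69(3), 2004.

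\bibitem{UY} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.}, 20(1), 1991.

\bibitem{Williams} R.~Williams. Faster all-pairs shortest paths via circuit complexity. In \emph{STOC}, 2014.

\bibitem{Zwick} U.~Zwick. All pairs shortest paths using bridging sets and rectangular matrix multiplication. \emph{J. ACM}, 49(3), 2002.

\end{thebibliography}

\end{document}
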